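\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{times}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\sI}{{\mathscr I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tensor}{\otimes}
\newcommand{\cob}{{\mathfrak d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\red}{\hfill $\diamond$}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{maincor}[thm]{\sc Corollary}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{d-thm}[lem]{\sc Theorem}
\newtheorem{prop}[lem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{\sc Remark}

\title{Extension of $\dbar$-closed forms from singular subvarieties of weakly pseudoconvex K\"ahler manifolds}
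\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, under curvature hypotheses of Ohsawa--Takegoshi type, $\dbar$-closed $(n,q)$-forms extend from subvarieties of a weakly pseudoconvex K\"ahler manifold. The subvariety may be singular and non-reduced, the metrics may have arbitrary plurisubharmonic singularities, and no boundary norm is required to be finite. This answers a question of Cao, Demailly and Matsumura, who treated holomorphically convex manifolds. We also obtain $L^2$ estimates that are uniform over all covering spaces, and Koll\'ar's injectivity, torsion-freeness and higher direct image vanishing theorems without any properness assumption. The cohomology groups involved need not be Hausdorff. The proof replaces the usual passage to the limit by a contraction, which comes from strong openness.
\end{abstract}

\maketitle

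\section{Introduction}

Let $(X,\omega)$ be a K\"ahler manifold of complex dimension $n$. We assume that $X$ is \emph{weakly pseudoconvex}, i.e., that it has a smooth plurisubharmonic exhaustion function $\Phi$, and we put $X_c:=\{\Phi<c\}$. Let $L\to X$ be a holomorphic line bundle with a singular Hermitian metric $e^{-\vp}$ whose local potentials are quasi-plurisubharmonic. Let $\psi\in L^1_{\loc}(X)$ be locally bounded above, and suppose that
\begin{equation}\label{curv}
\ii\di\dbar(\vp+\psi)\ge 0\quad\text{and}\quad \ii\di\dbar(\vp+(1+\delta)\psi)\ge 0
\end{equation}
for some $\delta>0$. (It is enough that \eqref{curv} hold on each $X_c$, with $\delta$ depending on $c$.) The quotient $\sI(\vp)/\sI(\vp+\psi)$ of multiplier ideals is supported on an analytic set $Z$. The extension problem asks whether every $\dbar$-closed $L$-valued $(n,q)$-form with coefficients in this quotient comes from a $\dbar$-closed form on $X$. In the basic example $\vp$ is smooth, $Z$ is the divisor of a section $f_Z$ of a line bundle $E_Z$ with smooth metric $e^{-\lambda_Z}$, and $\psi=\log(|f_Z|^2e^{-\lambda_Z})$.

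Three features of the problem should be kept in mind.
\begin{enumerate}
\item When $Z$ or the metric is singular, forms cannot be restricted to $Z$ pointwise. A closed form on $Z$ is instead given by a form $f\in L^2_{\loc}(e^{-\vp})$ on $X$ such that $\dbar f\in L^2_{\loc}(e^{-\vp-\psi})$. We say that $u$ \emph{extends} $f$ if $u-f\in L^2_{\loc}(e^{-\vp-\psi})$.
\item Extension theorems of Ohsawa--Takegoshi type need a finite boundary norm, such as $\int_Z|f|^2|df_Z|^{-2}e^{-\vp+\lambda_Z}$. In general this integral diverges as soon as two branches of $Z$ cross, and it has no meaning along a multiple component. Without it, the $L^2$ method produces only approximate extensions, with no bound on their norms.
\item If $X$ is holomorphically convex, the cohomology of coherent sheaves is Hausdorff, and approximate extension implies exact extension. On weakly pseudoconvex manifolds Hausdorffness fails, already for $H^1(X,\co)$ on certain quotients of $\C^2$ by discrete groups of translations \cite{kazama}. Limiting arguments and harmonic forms then see only the Hausdorff quotient of the cohomology.
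\end{enumerate}
Our main result is that extension is nevertheless always possible.

\begin{thm}[Extension of closed forms]\label{main}
Let the notation be as above, assume \eqref{curv}, and let $q\ge0$. If $f$ is an $L$-valued $(n,q)$-form on $X$ with $f\in L^2_{\loc}(e^{-\vp})$ and $\dbar f\in L^2_{\loc}(e^{-\vp-\psi})$, then there is an $L$-valued $(n,q)$-form $u$ on $X$ such that
\[
\dbar u=0\quad\text{and}\quad u-f\in L^2_{\loc}(e^{-\vp-\psi}).
\]
Consequently the restriction map
\[
H^q\big(X,K_X\tensor L\tensor\sI(\vp)\big)\to H^q\big(X,K_X\tensor L\tensor\sI(\vp)/\sI(\vp+\psi)\big)
\]
is surjective for every $q$.
\end{thm}

For holomorphically convex $X$ this is the theorem of Cao, Demailly and Matsumura \cite{cdm}, in the general form due to Zhou and Zhu \cite{zz}. Whether it remains true on weakly pseudoconvex K\"ahler manifolds was asked in \cite{cdm}. To our knowledge the answer is new even when $q=0$, the metrics are smooth, and $Z$ is a divisor with normal crossings. In the notation of McNeal and Varolin \cite{mv}, the case of a divisor reads as follows.

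\begin{thm}[Extension from an arbitrary hypersurface]\label{hyp}
Let $X$ be a weakly pseudoconvex K\"ahler manifold and $Z={\rm div}(f_Z)$ any effective divisor. Let $e^{-\vp}$ and $e^{-\lambda_Z}$ be smooth metrics for $L$ and $E_Z$ such that, for some $\delta>0$,
\[
\ii\di\dbar(\vp-\lambda_Z)+{\rm Ricci}(\omega)\ge0\quad\text{and}\quad \ii\di\dbar(\vp-(1+\delta)\lambda_Z)+{\rm Ricci}(\omega)\ge0 .
\]
If $\xi$ is a smooth $L$-valued $(0,q)$-form such that $\dbar\xi/f_Z$ is smooth, then there is a smooth $\dbar$-closed form $u$ on $X$ such that $(u-\xi)/f_Z$ is smooth. The map $H^q(X,L)\to H^q(Z,L|_Z)$ is surjective.
\end{thm}

Theorem \ref{main} rests on an estimate. If $\widetilde X\to X$ is a covering map, we pull back all the data and write $\widetilde X_c$ for the preimage of $X_c$. The number of sheets may be infinite.

\begin{thm}[Extension with $L^2$ bounds]\label{est}
Under the hypotheses of Theorem \ref{main}, let $a<b$. There is a constant $C$ with the following property. For every covering $\widetilde X\to X$, and every $L$-valued $(n,q)$-form $f$ on $\widetilde X_b$ for which the right hand side below is finite, there is a $\dbar$-closed form $u$ on $\widetilde X_a$ such that
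\[
\int_{\widetilde X_a}|u-f|^2_\omega e^{-\vp-\psi}dV_\omega\le C\int_{\widetilde X_b}\left(|f|_\omega^2e^{-\vp}+|\dbar f|_\omega^2e^{-\vp-\psi}\right)dV_\omega .
\]
\end{thm}

When $X$ is compact one can take $X_a=X_b=X$. Theorem \ref{est} is then an extension theorem for the \emph{unreduced} $L^2$ Dolbeault cohomology of infinite coverings, which is another setting where $\dbar$ need not have closed range.

We turn to Koll\'ar's theorems \cite{kollar}. The first is a special case of Theorem \ref{main}.

\begin{thm}[Injectivity]\label{inj}
Let $X$ be a weakly pseudoconvex K\"ahler manifold. Let $e^{-\vp}$ and $e^{-\mu}$ be singular metrics for line bundles $L$ and $M$, with $\ii\di\dbar\vp\ge\delta\ii\di\dbar\mu\ge0$ for some $\delta>0$. Let $s$ be a holomorphic section of $M$ that does not vanish identically on any component of $X$, and such that $|s|^2e^{-\mu}$ is locally bounded. Then for every $q$ the multiplication map
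\[
s:H^q\big(X,K_X\tensor L\tensor\sI(\vp)\big)\to H^q\big(X,K_X\tensor L\tensor M\tensor\sI(\vp+\mu)\big)
\]
is injective.
\end{thm}

The second follows from a simpler version of the same method.

\begin{thm}[Vanishing]\label{van}
Let $X$ be a connected weakly pseudoconvex K\"ahler manifold, and let $F:X\to (Y,\omega_Y)$ be a holomorphic map of generic rank $k$ to a Hermitian manifold. If $L$ has a singular metric $e^{-\vp}$ with $\ii\di\dbar\vp\ge F^*\omega_Y$, then
\[
H^q\big(X,K_X\tensor L\tensor\sI(\vp)\big)=0\quad\text{for all }q>n-k .
\]
\end{thm}

\begin{maincor}\label{direct}
Let $X$ be a connected weakly pseudoconvex K\"ahler manifold, and let $F:X\to Y$ be a holomorphic map, not necessarily proper, of generic rank $k$ to a complex manifold of dimension $k$. If $\ii\di\dbar\vp\ge0$, then the $\co_Y$-modules $R^qF_*(K_X\tensor L\tensor\sI(\vp))$ are torsion-free, and they vanish for $q>n-k$.
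\end{maincor}

\begin{rmk}
Weak pseudoconvexity cannot be replaced by the existence of a complete K\"ahler metric. The manifold $\C^2-\{0\}$ has such a metric, and $1/z_1$ does not extend from its hypersurface $\{z_2=0\}$. We also note two limitations. The constant in Theorem \ref{est} depends on the data over $X_b$ and is not universal. Moreover, we assume semipositivity of the curvature, whereas \cite{mv} works with partial positivity.
\red
\end{rmk}

Here is the idea of the proof. We must solve $\dbar v=\dbar f$ with $v\in L^2(e^{-\vp-\psi})$. Cutting $f$ off at the level $\psi=-t$ gives an approximate solution, whose error tends to $0$ and whose norm may tend to $\infty$ as $t\to\infty$. Instead of passing to the limit, we feed an approximate solution back into the construction. Only the part of it lying in a deep sublevel set of $\psi$ enters the new estimate. After a local modification that part is exponentially small, by strong openness. Each step therefore contracts both the solution and the error. Each step also shrinks the domain, and the iteration closes because the cost of shrinking by $\eta$ is polynomial in $1/\eta$.

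The extension of $\dbar$-closed forms of positive degree goes back to Manivel \cite{manivel} and Demailly \cite{dem-ot}, following \cite{ot}. For smooth hypersurfaces and smooth metrics it was studied by Koziarz \cite{koz} and Berndtsson \cite{bo} in the compact case, by McNeal and Varolin \cite{mv} on Stein manifolds, and by Chen and Rao \cite{cr} on weakly pseudoconvex manifolds. Demailly \cite{dem-nr} began the study of non-reduced subvarieties, which led to \cite{cdm} and \cite{zz}. Recently Qing, Zhou and Zhu \cite{qzz} obtained the optimal $L^2$ estimate for classes of finite boundary norm on holomorphically convex manifolds, and announced an optimal $L^2$ extension theorem for smooth forms on weakly pseudoconvex ones. The analytic approach to Koll\'ar's theorems is due to Enoki \cite{enoki} and Takegoshi \cite{tak}, and was extended to singular metrics by Fujino and Matsumura \cite{fm,mat}. There the manifold is compact or the map is proper.

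Several of our tools come from these works. Approximate solution of $\dbar$ is the method of \cite{dem-nr,cdm}, and we follow \cite{zz} in regularizing the two metrics in \eqref{curv} separately. Comparison of \v Cech and Dolbeault cohomology with $L^2$ bounds appears in \cite{koz,mat}. Demailly observed that some form of Cauchy inequality would be needed to obtain estimates in the non-reduced case. Ours is Lemma \ref{cauchy}, whose proof adapts the diagonal argument of \cite{del}. The Runge approximation in Section \ref{S:global} is of a classical kind. The new ingredient is the contraction in Section \ref{S:est}.

\section{Notation and Background}

\subsection{Weights and $L^2$ spaces}
Unless otherwise stated, forms take values in $L$ and have bidegree $(n,q)$ for some $q$. The operator $\dbar$ is taken in the sense of currents, and metrics that agree almost everywhere are identified. We say that $\Psi$ is a \emph{weight} if $e^{-\Psi}$ is a metric for $L$ whose local potentials are sums of a plurisubharmonic function and a locally bounded function. We write
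\[
\|v\|^2_{c,\Psi}:=\int_{X_c}|v|^2_\omega e^{-\Psi}dV_\omega .
\]
By H\"ormander's theorem \cite{hor}, the forms $v$ with $v,\dbar v\in L^2_{\loc}(e^{-\Psi})$ make up a fine resolution of $K_X\tensor L\tensor\sI(\Psi)$. Throughout, $\lambda:\R\to[0,1]$ is a fixed smooth function with $0\le\lambda'\le2$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

The arguments of Sections 2, 3 and 4 are written on $X$. They apply to any covering, with the same constants, if norms are taken over the preimages of the sets indicated. Indeed, the auxiliary metrics and cutoff functions are pulled back from $X$, the pullback of a complete metric is complete, and local estimates are applied on each sheet and summed. The one place that needs a further comment is Lemma \ref{reduce}.

\subsection{Strong openness and regularization}
We use the following two theorems.

\begin{d-thm}[Guan--Zhou \cite{gz}]\label{soc}
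If $\phi$ is plurisubharmonic near $x$ and $h\in\sI(\phi)_x$, then $h\in\sI(p\phi)_x$ for some $p>1$.
\end{d-thm}

\begin{d-thm}[Demailly--Peternell--Schneider \cite{dps}]\label{dps}
Let $e^{-\Psi}$ be a metric for $L$ near a compact set $K\subset X$, with $\ii\di\dbar\Psi\ge T$ for a continuous real $(1,1)$-form $T$. Let $m>0$. Then on a neighborhood of $K$ there are metrics $e^{-\Psi_\nu}$, $\nu\ge1$, with quasi-plurisubharmonic potentials, such that
\begin{enumerate}
\item[(a)] $\Psi_\nu$ decreases to $\Psi$, and is smooth outside a nowhere dense analytic set,
\item[(b)] $\ii\di\dbar\Psi_\nu\ge T-\ve_\nu\omega$ with $\ve_\nu\to0$, and
\item[(c)] $e^{m(\Psi_\nu-\Psi)}$ is integrable on $K$.
\end{enumerate}
\end{d-thm}

This is the equisingular approximation theorem of \cite{dps}, applied to $m\Psi$. Property (c) follows from the local integrability of $e^{-m\Psi}-e^{-m\Psi_\nu}$ asserted there. The theorem is stated in \cite{dps} for compact manifolds. Its proof glues finitely many local approximations and applies near any compact set, which is how it is used in \cite{mat,qzz}.

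\subsection{Approximate solutions of the $\dbar$-equation}
The next proposition is a variant of the approximate existence theorem of \cite{dem-nr,cdm}. We include the proof.

\begin{prop}\label{approx}
Let $c\in\R$ and $q\ge1$. Let $e^{-W_\nu}$ be metrics for $L$ on $X_c$ such that $W_\nu$ decreases almost everywhere to $W$, and $W_1$ is locally bounded above. Assume that $W_\nu$ is smooth outside a nowhere dense analytic subset $\Sigma_\nu$ of a neighborhood of $\overline{X_c}$. Let $g$ be a $\dbar$-closed $(n,q)$-form with $\|g\|_{c,W}<\infty$. Suppose that on $X_c-\Sigma_\nu$
\[
\ii\di\dbar W_\nu\ge\sum_l\ii\,\bar\tau_l\wedge\tau_l-\ve_\nu\omega\quad\text{and}\quad g=\dbar v+\sum_l\tau_l\wedge\alpha_l+e .
\]
Here $0\le\ve_\nu\to0$, the $\tau_l$ are finitely many continuous $(0,1)$-forms, and $\tau_l$, $v$, $\alpha=(\alpha_l)$ and $e$ may depend on $\nu$. If
\[
\limsup_\nu\left(\|v\|_{c,W_\nu}+\|\alpha\|_{c,W_\nu}\right)\le A\quad\text{and}\quad\limsup_\nu\|e\|_{c,W_\nu}\le B,
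\]
then $g=\dbar u+w$ on $X_c$, with $\|u\|_{c,W}\le A$ and $\|w\|_{c,W}\le B$.
\end{prop}

\begin{proof}
Fix a large $\nu$, and put
\[
A_\nu:=\|v\|_{c,W_\nu}+\|\alpha\|_{c,W_\nu}\quad\text{and}\quad B_\nu:=\|e\|_{c,W_\nu}+\sqrt{q\ve_\nu}\,\|\alpha\|_{c,W_\nu}.
\]
By \cite[Th\'eor\`eme 1.5]{dem-82}, $X_c-\Sigma_\nu$ has a complete K\"ahler metric $\hat\omega$. For $s>0$ we work with the complete metric $\omega_s=\omega+s\hat\omega$ and with $e^{-W_\nu}$. Passing from $\omega$ to $\omega_s$ does not increase the $L^2$ norms of forms of bidegree $(n,\cdot)$.

For a smooth, compactly supported $(n,q)$-form $\beta$, the Bochner--Kodaira inequality gives
\[
\sum_l\|(\tau_l\wedge)^*\beta\|^2\le\|\dbar^*\beta\|^2+\|\dbar\beta\|^2+q\ve_\nu\|\beta\|^2 .
\]
Hence
\[
|(g,\beta)|\le A_\nu\big(\|\dbar^*\beta\|+\|\dbar\beta\|\big)+B_\nu\|\beta\| .
\]
By completeness this holds for all $\beta\in{\rm Dom}(\dbar)\cap{\rm Dom}(\dbar^*)$. Since $g$ is closed, we may replace any $\beta\in{\rm Dom}(\dbar^*)$ by its projection onto $\ker\dbar$, and we find that $|(g,\beta)|\le A_\nu\|\dbar^*\beta\|+B_\nu\|\beta\|$. The Hahn--Banach theorem now gives $g=\dbar u+w$ with $\|u\|\le A_\nu$ and $\|w\|\le B_\nu$.

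Taking weak limits as $s\to0$, we obtain the same statement for the metric $\omega$. The equation holds across $\Sigma_\nu$ by \cite[Lemme 6.9]{dem-82}, because all its terms are locally square integrable. Finally, $W_\nu\le W_{\nu_0}$ for $\nu\ge\nu_0$. Along a subsequence, the forms $u$ and $w$ therefore converge weakly in every space $L^2(e^{-W_{\nu_0}})$. The required bounds follow by monotone convergence.
\end{proof}

\section{Improving integrability by local modifications}

In this section we show that, modulo exact forms, a square integrable form is square integrable for a slightly more singular weight. What matters is that shrinking the domain by $\eta$ costs only a power of $1/\eta$.

\subsection{A Cauchy inequality for singular weights}
Let $\mathbb B$ be the unit ball in $\C^n$.

\begin{lem}\label{cauchy}
Let $\phi_1,\phi_2\not\equiv-\infty$ be plurisubharmonic on a ball containing $\overline{\mathbb B}$. There are $\sigma\in(0,1]$ and $C>0$ such that, for every pseudoconvex open set $U\subset\frac12\mathbb B$, every $h\in\co(U)$ and every $r>0$,
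\[
\int_{\{z\in U\,;\ {\rm dist}(z,\di U)>r\}}|h|^2e^{-\phi_1-\sigma\phi_2}\le Cr^{-2n}\int_U|h|^2e^{-\phi_1}.
\]
\end{lem}

\begin{proof}
Near any point, the coherent sheaf $\sI(\phi_1)$ is generated by finitely many functions. By Theorem \ref{soc} they lie in $\sI(p\phi_1)$ for some $p>1$. A small positive power of $e^{-\phi_2}$ is locally integrable, so by H\"older's inequality they lie in $\sI(\phi_1+\sigma\phi_2)$ for small $\sigma$. By compactness we can choose $\sigma$ so that $\sI(\phi_1+\sigma\phi_2)=\sI(\phi_1)$ on the closure of $\frac12\mathbb B$. The closed graph theorem then gives
\begin{equation}\label{fixed}
\int_{\frac12\mathbb B}|G|^2e^{-\phi_1-\sigma\phi_2}\le C\int_{\mathbb B}|G|^2e^{-\phi_1}\quad\text{for all }G\in\co(\mathbb B).
\end{equation}

Apply the Ohsawa--Takegoshi theorem \cite{ot} to the diagonal in the bounded pseudoconvex set $\mathbb B\times U$, with the weight $\phi_1(z)$. We obtain a holomorphic function $H(z,w)$ with
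\[
H(w,w)=h(w)\quad\text{and}\quad\int_{\mathbb B\times U}|H(z,w)|^2e^{-\phi_1(z)}\le C_n\int_U|h|^2e^{-\phi_1}.
\]
If $z\in U$ and ${\rm dist}(z,\di U)>r$, the mean value inequality in the second variable gives
\[
|h(z)|^2\le Cr^{-2n}\int_U|H(z,w)|^2dV(w).
\]
Multiply by $e^{-\phi_1(z)-\sigma\phi_2(z)}$, integrate in $z$, and apply \eqref{fixed} to $G=H(\cdot,w)$.
\end{proof}

\subsection{Reduction to holomorphic coefficients}
Fix $b\in\R$ and finitely many weights near $\overline{X_b}$. Choose finitely many coordinate balls, each identified with $\mathbb B$, such that the concentric balls $\frac14\mathbb B$ cover $\overline{X_b}$. We may assume that, on a larger concentric ball, $L$ is trivial and each weight is plurisubharmonic up to a bounded function.

Let $0<\eta\le1$ and $c+\eta\le b$. Below, $C$ and $N$ denote constants that are independent of $c$ and $\eta$ and may change from line to line.

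Since $d\Phi$ is bounded near $\overline{X_b}$, there is a small constant $r_0>0$ for which the following construction is possible. Cover $\overline{X_c}$ by at most $C\eta^{-2n}$ balls of radius $r_0\eta$, each taken in one of the charts. We require that the concentric balls $U_i$ of radius $4r_0\eta$ lie in $X_{c+\eta}$ and in the half ball of their chart. Choose smooth functions $\rho_i\ge0$ on $X_c$, vanishing outside the concentric balls of radius $2r_0\eta$, with $\sum\rho_i=1$ and $|d\rho_i|\le C\eta^{-N}$.

Each intersection $U_I=U_{i_0}\cap\dots\cap U_{i_\ell}$ is a pseudoconvex open subset of the chart of $U_{i_0}$. In that chart, the common support of $\rho_{i_0},\dots,\rho_{i_\ell}$ has distance at least $\eta/C$ from $\di U_I$. By H\"ormander's theorem, $\dbar$ can be solved on $U_I$ for each of our weights, with a constant independent of $I$ and $\eta$.

For a \v Cech $\ell$-cochain $h=(h_I)$ of forms, let $\cob h$ be its coboundary, and put
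\[
\|h\|^2_\Psi:=\sum_I\int_{U_I}|h_I|^2_\omega e^{-\Psi}dV_\omega\quad\text{and}\quad
\pi(h):=\sum_I\rho_{i_0}\,\dbar\rho_{i_1}\wedge\dots\wedge\dbar\rho_{i_\ell}\wedge h_I .
\]
Only $\ell\le n+1$ will occur, so $\cob$ and $\pi$ have norm at most $C\eta^{-N}$. Since $\sum\dbar\rho_i=0$, on $X_c$ we have
\begin{equation}\label{collate}
\dbar\pi(h)=\pi(\cob h)+(-1)^\ell\pi(\dbar h).
\end{equation}

\begin{lem}\label{chase}
Let $\Psi'\le\Psi$ be two of the weights, and let $v$ be an $(n,q)$-form on $X_{c+\eta}$ for which $D:=\|v\|_{c+\eta,\Psi}+\|\dbar v\|_{c+\eta,\Psi'}$ is finite. Then on $X_c$
\[
v=\dbar\gamma+y+\pi(h),
\]
where $h$ is a $q$-cochain of holomorphic $n$-forms, $\gamma=0$ if $q=0$, and
\[
\|\gamma\|_{c,\Psi}+\|y\|_{c,\Psi'}+\|h\|_\Psi+\|\cob h\|_{\Psi'}\le C\eta^{-N}D .
\]
\end{lem}

\begin{proof}
We construct $\ell$-cochains $v^\ell$ of $(n,q-\ell)$-forms, for $0\le\ell\le q$, such that
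\[
\cob v^\ell=0\quad\text{and}\quad\|v^\ell\|_\Psi+\|\dbar v^\ell\|_{\Psi'}\le C\eta^{-N}D .
\]
Start with $v^0=(v|_{U_i})$. Given $v^\ell$, solve $\dbar y^\ell=\dbar v^\ell$ on each $U_I$ with estimates for the weight $\Psi'$. If $\ell<q$, solve $\dbar\gamma^\ell=v^\ell-y^\ell$ with estimates for the weight $\Psi$, and put $v^{\ell+1}=\cob\gamma^\ell$. Then $\dbar v^{\ell+1}=-\cob y^\ell$, so the induction continues.

At the last stage $h^q:=v^q-y^q$ is holomorphic, and $\cob h^q=-\cob y^q$ has the required bound for the weight $\Psi'$. By \eqref{collate}, for $\ell<q$,
\[
\pi(v^\ell)=\pi(y^\ell)+(-1)^\ell\big(\dbar\pi(\gamma^\ell)-\pi(v^{\ell+1})\big).
\]
Since $v=\pi(v^0)$, the lemma follows with $\gamma=\sum\pm\pi(\gamma^\ell)$, $y=\sum\pm\pi(y^\ell)$ and $h=\pm h^q$.
\end{proof}

\subsection{The gain of integrability}

\begin{prop}\label{gain}
Let $\Psi$ be a weight near $\overline{X_b}$, and let $\vt\le0$ be a function such that $\Psi+\vt$ is also a weight. There are $\sigma\in(0,1]$, $C$ and $N$ such that the following statements hold, with $\Psi_+:=\Psi+\sigma\vt$, whenever $0<\eta\le1$ and $c+\eta\le b$.
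\begin{enumerate}
\item[(a)] Every cochain $h$ of holomorphic $n$-forms satisfies $\|\pi(h)\|_{c,\Psi_+}\le C\eta^{-N}\|h\|_\Psi$.
\item[(b)] Every $(n,q)$-form $v$ on $X_{c+\eta}$ for which the right hand side below is finite can be written on $X_c$ as $v=\dbar\gamma+v^+$, with
\[
\|\gamma\|_{c,\Psi}+\|v^+\|_{c,\Psi_+}\le C\eta^{-N}\big(\|v\|_{c+\eta,\Psi}+\|\dbar v\|_{c+\eta,\Psi_+}\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
In each chart, let $\phi_1$ and $\phi_2$ be plurisubharmonic functions that differ from $\Psi$ and $\Psi+\vt$ by bounded functions. Then $\Psi_+=(1-\sigma)\Psi+\sigma(\Psi+\vt)$ is a weight. As $\phi_1$ is bounded above, $\Psi_+\ge\phi_1+\sigma\phi_2-C$. Choose $\sigma$ so small that Lemma \ref{cauchy} holds in all the charts. That lemma, with $U=U_I$ and $r=\eta/C$, gives (a). For (b), apply Lemma \ref{chase} with $\Psi'=\Psi_+$, and put $v^+=y+\pi(h)$.
\end{proof}

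\section{Proof of Theorem \ref{est}}\label{S:est}

We may assume that $b-a\le1$. We may also assume that $\delta\le1$, since \eqref{curv} persists when $\delta$ decreases. After subtracting a constant, $\psi\le0$ near $\overline{X_b}$. Put
\[
\Psi:=\vp+\psi,\qquad\vt:=\delta\psi,\qquad\Xi:=\Psi+\vt .
\]
The metrics $e^{-\Psi}$ and $e^{-\Xi}$ have semipositive curvature, and $\vp=\Psi-\vt/\delta$. Let $\sigma$ and $\Psi_+=\Psi+\sigma\vt$ be given by Proposition \ref{gain}, and put $b':=(a+b)/2$. Let $f$ be the form to be extended. By homogeneity we may assume that
\[
\|f\|_{b,\vp}+\|\dbar f\|_{b,\Psi}\le1 .
\]
Constants in this section depend neither on $f$ nor on the covering.

\subsection{A preliminary reduction}

\begin{lem}\label{reduce}
There are $m>0$ and $C>0$, depending only on the data, such that on $X_{b'}$
\[
f=\dbar\gamma+y+f_0,\quad\text{with}\quad\|y\|_{b',\Psi}+\|f_0\|_{b',\vp}+\|\dbar f_0\|_{b',\Psi_+}\le C .
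\]
Moreover, $\int_{X_{b'}}|f_0|^2_\omega e^{-\vp}\,G\,dV_\omega<\infty$ for every non-negative $G\in L^m(X_{b'})$.
\end{lem}

\begin{proof}
Apply Lemma \ref{chase} to the weights $\Psi\le\vp$, with $c=b'$ and $\eta=b-b'$, and put $f_0=\pi(h)$. By \eqref{collate}, $\dbar f_0=\pi(\cob h)$. The cochain $\cob h$ is holomorphic, and $\|\cob h\|_\Psi\le C$. Proposition \ref{gain}(a) therefore bounds $\|\dbar f_0\|_{b',\Psi_+}$.

For the last statement, let $S=|f_0|^2_\omega$, computed in the local frames of $L$. On a covering, let $S$ be the sum of this quantity over the sheets, so that $S$ is in either case a function on the base. It is bounded, by the mean value inequality for the $h_I$. Apply Lemma \ref{cauchy} with $\phi_1$ and $\phi_2$ both equal to the plurisubharmonic part of $\vp$. This shows that $Se^{-p\vp}$ is integrable, for some $p>1$ depending only on the data. Hence $Se^{-\vp}\in L^p$, and we take for $m$ the exponent conjugate to $p$.
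\end{proof}

Put $g:=\dbar f_0$. It now suffices to find $v$ on $X_a$ with
\begin{equation}\label{goal}
\dbar v=g\quad\text{and}\quad\|v\|_{a,\Psi}\le C ,
\end{equation}
since $u=f-y-v$ is then the required extension. If $q=n$ then $g=0$, so we assume that $q<n$.

\subsection{Improving an approximate solution}
The following lemma is the main step. Its point is that the given approximate solution $u^+$ appears on the right with a small coefficient.

\begin{lem}\label{key}
Let $a\le c\le b'$, and suppose that $g=\dbar u^++w^+$ on $X_c$, where $u^+$ and $w^+$ have finite norm for the weight $\Psi_+$. Then for every $t\ge0$ we can write $g=\dbar u'+w'$ on $X_c$, with
\[
\|u'\|_{c,\Psi}\le Ce^{t/\delta}+Ce^{-\sigma t/4}\|u^+\|_{c,\Psi_+}\quad\text{and}\quad\|w'\|_{c,\Psi}\le Ce^{-\sigma t/4}\|w^+\|_{c,\Psi_+}.
\]
The constant $C$ is independent of $c$, $t$, $u^+$ and $w^+$.
\end{lem}

\begin{proof}
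Let $\Psi_\nu$ and $\Xi_\nu$ be the approximations of $\Psi$ and $\Xi$ given by Theorem \ref{dps} near $\overline{X_b}$, with $T=0$. We arrange that $e^{(\Xi_1-\Xi)/\delta}\in L^m(X_b)$, where $m$ is as in Lemma \ref{reduce}. Let $\Sigma_\nu$ be an analytic set outside which $\Psi_\nu$ and $\Xi_\nu$ are smooth, and put $\vt_\nu:=\Xi_\nu-\Psi_\nu$. Set
\[
\chi(x):=\frac\sigma2\int_{-\infty}^x\lambda,\qquad W_\nu:=\Psi_\nu+\chi(\vt_\nu+t),\qquad W:=\Psi+\chi(\vt+t).
\]
Since $0\le\chi'\le\frac12$, the expression $x_1+\chi(x_2-x_1+t)$ is non-decreasing in both $x_1$ and $x_2$. Thus $W_\nu$ decreases to $W$ almost everywhere, and $W_1$ is locally bounded above. Moreover
\begin{equation}\label{W}
W_\nu\ge\Psi_\nu\ge\Psi\quad\text{and}\quad \Psi\le W\le\Psi+\sigma t/2 ,
\end{equation}
the last inequality because $\vt\le0$. Outside $\Sigma_\nu$,
\[
\ii\di\dbar W_\nu=(1-\chi')\ii\di\dbar\Psi_\nu+\chi'\ii\di\dbar\Xi_\nu+\chi''\ii\di\vt_\nu\wedge\dbar\vt_\nu\ge\ii\,\bar\tau\wedge\tau-\ve_\nu\omega ,
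\]
where $\tau:=(\sigma\lambda'/2)^{1/2}\,\dbar\vt_\nu$. Here and below, $\lambda'$, $\chi'$ and $\chi''$ are evaluated at $\vt_\nu+t$.

Let $\theta:=1-\lambda(\vt_\nu+t)$. From $g=\dbar f_0=\dbar u^++w^+$ we get, outside $\Sigma_\nu$,
\begin{equation}\label{identity}
g=\dbar\big((1-\theta)f_0+\theta u^+\big)+\dbar\theta\wedge(f_0-u^+)+\theta w^+ .
\end{equation}
This has the form $\dbar v+\tau\wedge\alpha+e$, with
\[
v=(1-\theta)f_0+\theta u^+,\qquad\alpha=-(2\lambda'/\sigma)^{1/2}(f_0-u^+),\qquad e=\theta w^+ .
\]
In these three forms, $f_0$ occurs only where $\vt_\nu>-t$, while $u^+$ and $w^+$ occur only where $\vt_\nu<1-t$.

We estimate the two kinds of terms. First,
\[
\Psi_\nu+\sigma\vt_\nu=(1-\sigma)\Psi_\nu+\sigma\Xi_\nu\ge\Psi_+ ,
\]
and so
\[
\int_{X_c\cap\{\vt_\nu<1-t\}}|u^+|^2_\omega e^{-\Psi_\nu}dV_\omega\le e^{\sigma(1-t)}\|u^+\|^2_{c,\Psi_+} .
\]
The same holds for $w^+$. Second,
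\[
\Psi_\nu-\frac{\vt_\nu}\delta=\Big(1+\frac1\delta\Big)\Psi_\nu-\frac{\Xi_\nu}\delta\ge\vp-\frac{\Xi_\nu-\Xi}\delta ,
\]
and so
\[
\int_{X_c\cap\{\vt_\nu>-t\}}|f_0|^2_\omega e^{-\Psi_\nu}dV_\omega\le e^{t/\delta}\int_{X_{b'}}|f_0|^2_\omega e^{-\vp}e^{(\Xi_\nu-\Xi)/\delta}dV_\omega .
\]
The last integral is finite for $\nu=1$, by Lemma \ref{reduce}. By dominated convergence it tends to $\|f_0\|^2_{b',\vp}\le C$.

Proposition \ref{approx} therefore applies, with
\[
A=Ce^{t/(2\delta)}+Ce^{-\sigma t/2}\|u^+\|_{c,\Psi_+}\quad\text{and}\quad B=Ce^{-\sigma t/2}\|w^+\|_{c,\Psi_+}.
\]
By \eqref{W}, passing from the weight $W$ to the weight $\Psi$ multiplies norms by at most $e^{\sigma t/4}$. Since $\sigma/4+1/(2\delta)\le1/\delta$, the lemma follows.
\end{proof}

\subsection{The contraction}
Let $c_j:=b'-2^{-j}(b'-a)$, so that $c_0=a$ and $c_j$ increases to $b'$.

\begin{lem}\label{step}
There are constants $C_1,N_1\ge1$ with the following property. Suppose that $g=\dbar u+w$ on $X_{c_{j+1}}$, where $u$ and $w$ have finite norm for the weight $\Psi$. Then for every $t\ge0$ we can write $g=\dbar u'+w'$ on $X_{c_j}$, with
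\begin{align*}
\|u'\|_{c_j,\Psi}&\le C_1e^{t/\delta}+C_12^{N_1j}e^{-\sigma t/4}\big(1+\|u\|_{c_{j+1},\Psi}+\|w\|_{c_{j+1},\Psi}\big),\\
\|w'\|_{c_j,\Psi}&\le C_12^{N_1j}e^{-\sigma t/4}\|w\|_{c_{j+1},\Psi}.
\end{align*}
\end{lem}

\begin{proof}
We use Proposition \ref{gain}(b) twice, with $\eta=(c_{j+1}-c_j)/2$. The form $w$ is closed, so on $X_{c_j+\eta}$ we have $w=\dbar\gamma+w^+$ with
\[
\|\gamma\|_{c_j+\eta,\Psi}+\|w^+\|_{c_j+\eta,\Psi_+}\le C\eta^{-N}\|w\|_{c_{j+1},\Psi}.
\]
Now $\dbar(u+\gamma)=g-w^+$ has finite norm for the weight $\Psi_+$, and $\|g\|_{b',\Psi_+}\le C$. Thus on $X_{c_j}$ the form $u+\gamma$ differs by an exact form from a form $u^+$ with
\[
\|u^+\|_{c_j,\Psi_+}\le C\eta^{-N}\big(1+\|u\|_{c_{j+1},\Psi}+\|w\|_{c_{j+1},\Psi}\big).
\]
We have $g=\dbar u^++w^+$ on $X_{c_j}$, and Lemma \ref{key} completes the proof.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{est}}
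Put $R:=2^{4N_1/(\sigma\delta)}$ and $\ve:=1/(4R)$. Define $t_j\ge0$ by
\[
C_12^{N_1j}e^{-\sigma t_j/4}=\ve,\qquad\text{so that}\qquad e^{t_j/\delta}=(C_1/\ve)^{4/(\sigma\delta)}R^j .
\]
Fix an integer $J\ge1$. Start on $X_{c_J}$ with the trivial decomposition $u_J=0$, $w_J=g$. Apply Lemma \ref{step} with $t=t_j$, for $j=J-1,\dots,0$ in turn. We obtain decompositions $g=\dbar u_j+w_j$ on $X_{c_j}$. The numbers $M_j:=\|u_j\|_{c_j,\Psi}+\|w_j\|_{c_j,\Psi}$ satisfy
\[
M_j\le C_2R^j+2\ve M_{j+1}\quad\text{and}\quad M_J\le C_2 ,
\]
with $C_2$ independent of $j$ and $J$. Since $2\ve R=\frac12$, it follows that
\[
\|u_0\|_{a,\Psi}\le M_0\le C_2\sum_{j=0}^{J-1}(2\ve R)^j+(2\ve)^JC_2\le3C_2 .
\]
On the other hand, $\|w_0\|_{a,\Psi}\le\ve^JC_2$. Let $J\to\infty$. Any weak limit $v$ of the forms $u_0$ satisfies \eqref{goal}, and Theorem \ref{est} is proved.
\qed

\section{Proofs of Theorems \ref{main}, \ref{hyp} and \ref{inj}}\label{S:global}

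\subsection{From sublevel sets to the whole manifold}

\begin{prop}\label{runge}
Let $\ii\di\dbar\Psi\ge0$ on $X$, and let $g$ be an $(n,q+1)$-form. Suppose that for every $c$ the equation $\dbar v=g$ has a solution on $X_c$ with $\|v\|_{c,\Psi}<\infty$. Then it has a solution $v\in L^2_{\loc}(X,e^{-\Psi})$.
\end{prop}

\begin{proof}
We first show that a closed $(n,q)$-form $z$ with $\|z\|_{c+2,\Psi}<\infty$ can be approximated, in the norm $\|\cdot\|_{c,\Psi}$, by closed forms on $X_{c+3}$ of finite norm. For $q=n$ it is enough to extend $z$ by zero, so let $q<n$.

Put $\theta:=1-\lambda(\Phi-c-1)$. Choose a smooth, convex, non-decreasing function $\chi$ that vanishes on $(-\infty,c]$ and satisfies $\chi\ge1$ and $\chi''\ge1$ on $[c+1,c+2]$. Let $\Psi_\nu$ be given by Theorem \ref{dps} near $\overline{X_{c+3}}$, with $T=0$. For $k\ge1$, put
\[
W_\nu:=\Psi_\nu+k\chi(\Phi),\qquad W:=\Psi+k\chi(\Phi),\qquad\tau:=(k\chi''(\Phi))^{1/2}\,\dbar\Phi .
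\]
Then $\ii\di\dbar W_\nu\ge\ii\,\bar\tau\wedge\tau-\ve_\nu\omega$. Moreover $\dbar(\theta z)=\tau\wedge\alpha$, where $\alpha$ is supported in $\{c+1\le\Phi\le c+2\}$ and $|\alpha|\le2|z|$. Proposition \ref{approx}, with $B=0$, gives a form $u$ on $X_{c+3}$ with
\[
\dbar u=\dbar(\theta z)\quad\text{and}\quad\|u\|_{c+3,W}\le2e^{-k/2}\|z\|_{c+2,\Psi}.
\]
On $X_c$ we have $\theta=1$ and $W=\Psi$. The closed forms $\theta z-u$ therefore converge to $z$ there as $k\to\infty$.

Now choose solutions $v_j$ of $\dbar v_j=g$ on $X_{j+2}$, of finite norm. By the approximation just proved, we can successively add closed forms to the $v_{j+1}$ so that $\|v_{j+1}-v_j\|_{j,\Psi}\le2^{-j}$. The sequence $v_j$ then converges in $L^2_{\loc}(X,e^{-\Psi})$ to a solution.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $\Psi=\vp+\psi$. By Theorem \ref{est}, the equation $\dbar v=\dbar f$ has a solution on each $X_c$ with $\|v\|_{c,\Psi}<\infty$. By Proposition \ref{runge} it has a solution $v\in L^2_{\loc}(X,e^{-\Psi})$, and $u=f-v$ is the required extension.

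In terms of the $L^2$ Dolbeault resolutions, we have shown that the map
\begin{equation}\label{injective}
H^{q+1}\big(X,K_X\tensor L\tensor\sI(\vp+\psi)\big)\to H^{q+1}\big(X,K_X\tensor L\tensor\sI(\vp)\big)
\end{equation}
is injective for every $q\ge0$. By the long exact sequence in cohomology, this is equivalent to the surjectivity asserted in the theorem.
\qed

\subsection{Proof of Theorem \ref{hyp}}
Apply Theorem \ref{main} to $L\tensor K_X^*$, with the metric induced by $e^{-\vp}$ and $\omega$, and to $\psi=\log(|f_Z|^2e^{-\lambda_Z})$. Condition \eqref{curv} follows from the hypotheses and the Poincar\'e--Lelong formula. The two multiplier ideals are $\co_X$ and $\co_X(-Z)$, which gives the surjectivity statement.

The smooth closed form $\dbar\xi/f_Z$ defines a class in $H^{q+1}(X,L\tensor E_Z^*)$ whose image under \eqref{injective} is zero. Hence $\dbar\xi/f_Z=\dbar\gamma$ for a smooth form $\gamma$, and we take $u=\xi-f_Z\gamma$.
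\qed

\subsection{Proof of Theorem \ref{inj}}
The case $q=0$ is clear. For $q\ge1$, apply \eqref{injective} to $L\tensor M$ with the metric $e^{-\vp-\mu}$, and to $\psi=\log|s|^2-\mu$. Condition \eqref{curv} holds because
\[
\vp+\mu+\psi=\vp+\log|s|^2\quad\text{and}\quad\vp+\mu+(1+\delta)\psi=(\vp-\delta\mu)+(1+\delta)\log|s|^2 .
\]
Since $\sI(\vp+\log|s|^2)=s\cdot\sI(\vp)$, the map \eqref{injective} is identified with multiplication by $s$.
\qed

\section{Proof of Theorem \ref{van}}

Let $q>n-k$, where we may assume that $1\le q\le n$. Let $g\in L^2_{\loc}(e^{-\vp})$ be a closed $(n,q)$-form. By Proposition \ref{runge}, it suffices to solve $\dbar v=g$ on each $X_a$ with $\|v\|_{a,\vp}<\infty$. Fix $a$, and put $b=a+1$.

\subsection{The degeneracy of the curvature}
The section $\Lambda^kdF$ of the Hermitian bundle $\Lambda^kT^*_X\tensor F^*\Lambda^kT_Y$ is holomorphic and not identically zero. Let $\vt:=\log|\Lambda^kdF|^2-C$, with $C$ so large that $\vt\le0$ near $\overline{X_b}$. Then $\vp$ and $\vp+\vt$ are weights. Let $\sigma$ and $\vp_+=\vp+\sigma\vt$ be given by Proposition \ref{gain}.

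Choose finitely many smooth $(0,1)$-forms $\beta_l$ on $Y$ such that $\sum\ii\,\bar\beta_l\wedge\beta_l$ is at most $\omega_Y$ and is positive definite on $F(\overline{X_b})$. Put
\[
\tau_l:=F^*\beta_l\quad\text{and}\quad T:=\sum\ii\,\bar\tau_l\wedge\tau_l\le\ii\di\dbar\vp .
\]
On $X_b$ the eigenvalues of $T$ are bounded, and the product of the $k$ largest is at least $e^{\vt}/C$. Each of these $k$ eigenvalues is therefore at least $e^\vt/C$, for a larger $C$.

On $(n,q)$-forms, the eigenvalues of the operator $\sum(\tau_l\wedge)(\tau_l\wedge)^*$ are the sums of $q$ eigenvalues of $T$. As $q>n-k$, each such sum contains one of the $k$ largest. It follows that, where $\vt>-\infty$, every $(n,q)$-form $w$ can be written as
\begin{equation}\label{division}
w=\sum\tau_l\wedge\alpha_l\quad\text{with}\quad|\alpha|^2\le Ce^{-\vt}|w|^2 .
\end{equation}

\subsection{End of the proof of Theorem \ref{van}}
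Let $c_j:=a+2^{-j}$ and $w_0:=g$. Suppose that $w_j$ is a closed form on $X_{c_j}$ of finite norm. By Proposition \ref{gain}(b), on $X_{c_{j+1}}$ we have $w_j=\dbar\gamma+w^+$, with
\[
\|\gamma\|_{c_{j+1},\vp}+\|w^+\|_{c_{j+1},\vp_+}\le C2^{Nj}\|w_j\|_{c_j,\vp}.
\]
Given $t\ge0$, decompose $w^+$ by \eqref{division} on the set $\{\vt>-t\}$, and let $e$ be the part of $w^+$ on the complementary set. Apply Proposition \ref{approx} to $w^+$, with the approximations of $\vp$ that Theorem \ref{dps} provides for the form $T$. We obtain $w_j=\dbar u_j+w_{j+1}$ on $X_{c_{j+1}}$, with
\[
\|u_j\|_{c_{j+1},\vp}\le C_32^{Nj}e^{t/2}\|w_j\|_{c_j,\vp}\quad\text{and}\quad\|w_{j+1}\|_{c_{j+1},\vp}\le C_32^{Nj}e^{-\sigma t/2}\|w_j\|_{c_j,\vp},
\]
where $C_3\ge1$ is independent of $j$ and $t$.

Put $R:=2^{N(1+1/\sigma)}$, and at the $j$th step choose $t$ so that $C_32^{Nj}e^{-\sigma t/2}=1/(2R)$. Then
\[
\|w_j\|_{c_j,\vp}\le(2R)^{-j}\|g\|_{b,\vp}\quad\text{and}\quad\|u_j\|_{c_{j+1},\vp}\le CR^j\|w_j\|_{c_j,\vp}\le C2^{-j}\|g\|_{b,\vp}.
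\]
The series $v=\sum u_j$ converges on $X_a$, and $\dbar v=g$.
\qed

\subsection{Proof of Corollary \ref{direct}}
Let $U\subset Y$ be a coordinate ball, identified with the unit ball. The function $\Phi-\log(1-|F|^2)$ is a plurisubharmonic exhaustion of $F^{-1}(U)$. Since $X$ is connected, $F$ has generic rank $k$ on every component of $F^{-1}(U)$. A non-zero $s\in\co(U)$ therefore pulls back to a function that does not vanish identically on any component.

By Theorem \ref{inj}, with $M$ trivial and $\mu=0$, multiplication by $s$ is injective on the group $H^q(F^{-1}(U),K_X\tensor L\tensor\sI(\vp))$. This group vanishes for $q>n-k$, by Theorem \ref{van} applied on each component to $\vp+|F|^2$, which has the same multiplier ideal as $\vp$. The corollary follows by taking the direct limit over $U$.
\qed

\begin{thebibliography}{99}

\bibitem{bo} B. Berndtsson, \emph{$L^2$-extension of $\dbar$-closed forms}, Illinois J. Math. 56 (2012), 21--31.

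\bibitem{cdm} J. Cao, J.-P. Demailly and S. Matsumura, \emph{A general extension theorem for cohomology classes on non reduced analytic subspaces}, Sci. China Math. 60 (2017), 949--962.

\bibitem{cr} J. Chen and S. Rao, \emph{$L^2$ extension of $\dbar$-closed forms on weakly pseudoconvex K\"ahler manifolds}, arXiv:2009.14101.

\bibitem{dem-82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem{dem-ot} J.-P. Demailly, \emph{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, in Complex analysis and geometry (Paris, 1997), Progr. Math. 188, Birkh\"auser, 2000, 47--82.

\bibitem{dem-nr} J.-P. Demailly, \emph{Extension of holomorphic functions defined on non reduced analytic subvarieties}, in The legacy of Bernhard Riemann after one hundred and fifty years, Vol. I, International Press, 2016, 191--222.

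\bibitem{del} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. 48 (2000), 137--156.

\bibitem{dps} J.-P. Demailly, T. Peternell and M. Schneider, \emph{Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001), 689--741.

\bibitem{enoki} I. Enoki, \emph{Kawamata--Viehweg vanishing theorem for compact K\"ahler manifolds}, in Einstein metrics and Yang--Mills connections, Dekker, 1993, 59--68.

\bibitem{fm} O. Fujino and S. Matsumura, \emph{Injectivity theorem for pseudo-effective line bundles and its applications}, Trans. Amer. Math. Soc. Ser. B 8 (2021), 849--884.

\bibitem{gz} Q. Guan and X. Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015), 605--616.

\bibitem{hor} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

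\bibitem{kazama} H. Kazama, \emph{$\dbar$ cohomology of $(H,C)$-groups}, Publ. Res. Inst. Math. Sci. 20 (1984), 297--317.

\bibitem{kollar} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986), 11--42.

\bibitem{koz} V. Koziarz, \emph{Extensions with estimates of cohomology classes}, Manuscripta Math. 134 (2011), 43--58.

\bibitem{manivel} L. Manivel, \emph{Un th\'eor\`eme de prolongement $L^2$ de sections holomorphes d'un fibr\'e hermitien}, Math. Z. 212 (1993), 107--122.

\bibitem{mat} S. Matsumura, \emph{Injectivity theorems with multiplier ideal sheaves for higher direct images under K\"ahler morphisms}, arXiv:1607.05554.

\bibitem{mv} J. D. McNeal and D. Varolin, \emph{$L^2$ extension of $\dbar$-closed forms from a hypersurface}, arXiv:1502.08054.

\bibitem{ot} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204.

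\bibitem{qzz} C. Qing, X. Zhou and L. Zhu, \emph{Optimal $L^2$ extension of cohomology classes and positivity of higher direct images}, arXiv:2612.01993.

\bibitem{tak} K. Takegoshi, \emph{Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math. Ann. 303 (1995), 389--416.

\bibitem{zz} X. Zhou and L. Zhu, \emph{Extension of cohomology classes and holomorphic sections defined on subvarieties}, J. Algebraic Geom. 31 (2022), 137--181.

\end{thebibliography}

\end{document}
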